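\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\bE{\mathbf E}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\F{\mathbb F}
\def\cE{\mathcal E}
\def\one{\mathbf 1}
\def\tod{\overset{d}{\longrightarrow}}
\def\TW{\mathrm{TW}_{\mathrm{GUE}}}
\def\Sp{\mathrm{Sp}}

\title{Tracy--Widom Fluctuations of Entanglement Near the Butterfly Cone in Random Clifford Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the entanglement produced by a one-dimensional brickwork circuit of independent uniform Clifford gates, acting on qubits or on qudits of any fixed prime dimension. We prove that the entropy across a cut slightly inside the butterfly cone has GUE Tracy--Widom fluctuations. We also prove, for these circuits, the prediction of Jonay, Huse and Nahum that the entanglement line tension is tangent to the diagonal at the butterfly velocity, and we find its exact curvature there. The proofs represent the entropy through a last passage problem whose changes of level are decided by a biased coin, and compare this problem with its Brownian version.
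\end{abstract}

\tableofcontents

\section{Introduction and main results}

A random quantum circuit is a model of chaotic many-body dynamics in which independent random gates act on neighboring sites of a chain. Circuits of Clifford gates are among the most studied examples, since they can be simulated on thousands of qubits. Nahum, Ruhman, Vijay and Haah \cite{NRVH} proposed that the entanglement entropy, viewed as a function of the position of the cut, grows like an interface in the KPZ universality class. Clifford circuits supplied their main numerical evidence.

The point-to-point height function of this interface is the operator entanglement $S(t,x)$ of a circuit of depth $t$, cut at $0$ on the input side and at $x$ on the output side. The following behavior is expected (see \cite{NRVH,JHN,ZN}).
\begin{enumerate}
\item The ratio $S(t,ut)/t$ converges to a convex function $\cE(u)$, the \emph{line tension}.
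\item If $v$ is the \emph{butterfly velocity}, at which the support of a local operator spreads, then $\cE(v)=v$ and $\cE'(v)=1$. This is the prediction of Jonay, Huse and Nahum \cite{JHN}.
\item Inside the butterfly cone $|x|<vt$, the fluctuations of $S(t,x)$ have exponent $1/3$ and follow the GUE Tracy--Widom law $\TW$.
\end{enumerate}

At fixed local dimension, what can be computed exactly is the averaged purity, that is, the mean of the exponential of $-S$. It solves a discrete heat equation \cite{NVH,KRPS}. This identifies $v$ and accounts for the relation $\cE(v)=v$. Inside the cone it gives only a lower bound on $\cE$, so it neither excludes a corner at $v$ nor describes the fluctuations. For Haar gates, KPZ behavior has been derived in the limit of infinite local dimension \cite{NRVH} and by a replica expansion around that limit \cite{ZN}. The relations in item 2 also appear in holographic theories \cite{Mezei}. Line tensions of Clifford circuits are studied in \cite{SGGH}, and Thakur and Roy \cite{TR} recently reported numerical Tracy--Widom profiles for a different information-theoretic observable. For uniform Clifford gates in a fixed local dimension, we know of no proof of the tangency in item 2, or of a Tracy--Widom limit in any regime.

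In this work we prove items 1 and 2 for these circuits, and we prove item 3 in a polynomially wide region along the boundary of the cone. The plan comes from the treatment of one-sided ballistic deposition by Groisman, Ram\'irez, Saglietti and Zaninovich \cite{GRSZ}. They write the height of a model with no known exact solution as a last passage value, and then replace the noise by Brownian motions in a region where paths change level rarely. For ordinary last passage percolation this comparison is due to Glynn and Whitt \cite{GW}, Bodineau and Martin \cite{BM}, and Baik and Suidan \cite{BS}. See \cite{GRSZ2} for an application to random walks in random environment. Here the boundary of the butterfly cone plays the role of the axis. There are two new obstacles: the update rule for the entropy depends on information that the entropy does not record, and the interaction between levels goes in both directions.

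We now define the model. Fix a prime $p$ and place a qudit $\mathbb C^p$ at each site of $\Z+\frac12$. The case $p=2$ is that of qubits. For $m\in\N=\{1,2,\dots\}$, the $m$-th layer of the circuit applies a gate to the sites $x\pm\frac12$ for every integer $x\equiv m \pmod 2$. The gates are independent and uniform on the two-qudit Clifford group modulo phases.

Given integers $t\ge0$ and $x$, take an integer $n>|x|+t+1$. Put each site of $(-n,n)$ in a Bell pair with its own reference qudit, and apply the gates of the first $t$ layers that lie in $(-n,n)$. Then $S(t,x)$ is the von Neumann entropy, in base $p$, of the subsystem formed by the sites to the left of $x$ and the references of the sites to the left of $0$. It does not depend on $n$, and all R\'enyi entropies take the same value (see Section~\ref{sec:rank}). If the references of the two halves are placed at the corresponding ends of the chain, $S(t,x)$ is the ordinary entanglement at the cut $x$ for a state with initial profile $S(0,x)=|x|$.

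Throughout, we write
\[
v:=\frac{p^2-1}{p^2+1},\qquad \sigma:=\frac{2p}{p^2+1},\qquad \kappa:=\sigma\sqrt{\frac{p-1}{p+1}} .
\]
Constants $c,C>0$ depend only on $p$ and may change from line to line. We let $\lambda^{\max}_k$ be the top eigenvalue of the $k\times k$ GUE with weight $e^{-s^2/2}$, so that \cite{TW94}
\begin{equation}\label{eq:TW}
k^{1/6}(\lambda_k^{\max}-2\sqrt k)\tod\TW .
\end{equation}
Let $(\phi_m)_{m\ge0}$ be the orthonormal polynomials of the standard Gaussian measure $\mu$. For $\beta\in\R$, the \emph{discrete Hermite ensemble} $Z_\beta$ is the determinantal point process on $\N_0$ with kernel
\[
K_\beta(m,n):=\int_\beta^\infty\phi_m\phi_n\,d\mu .
\]

\subsection{Fluctuations of the entropy}

By symmetry, it is enough to consider the right boundary of the cone.

\begin{theorem}\label{thm:1}
Let $x:\N\to\Z$, and set
\[
\beta(t):=\frac{vt-x(t)}{\kappa\sqrt t},\qquad \alpha(t):=\frac{\beta(t)^2}{4}.
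\]
The following hold as $t\to\infty$.
\begin{enumerate}
\item[i.] If $\beta(t)\to+\infty$ and $\alpha(t)=o\big(t^{3/11}(\log t)^{-12/11}\big)$, then
\[
\frac{x(t)+\alpha(t)-S(t,x(t))}{\alpha(t)^{1/3}}\tod\TW .
\]
\item[ii.] If $\beta(t)\to\beta\in\R$, then $S(t,x(t))-x(t)\tod\xi_\beta$, where $\xi_\beta$ takes values in $\N_0$ and its law is determined by
\begin{equation}\label{eq:xi}
\E\prod_{i\ge\xi_\beta}\frac1{1+\zeta p^{-i}}=\E\prod_{i\in Z_\beta}\frac1{1+\zeta p^{-i}},\qquad\zeta>0 .
\end{equation}
\item[iii.] If $\beta(t)\to+\infty$ and $\alpha(t)=o(t)$, then $\big(S(t,x(t))-x(t)\big)/\alpha(t)\to1$ in probability.
\end{enumerate}
\end{theorem}

Part (i) covers $x(t)=\lfloor vt-t^\gamma\rfloor$ for all $\gamma\in(\frac12,\frac7{11})$. We do not expect $\frac7{11}$ to be optimal. Our method does not give the fluctuations along a fixed ray $x=ut$ with $|u|<v$, or those for a product initial state, and these cases of the KPZ conjecture remain open.

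\subsection{The line tension}

Our second result does concern fixed rays.

\begin{theorem}\label{thm:2}
There is a deterministic, even, convex function $\cE$ such that $S(t,\lfloor ut\rfloor)/t\to\cE(u)$ almost surely for every $u\in\R$. It satisfies $\cE(u)=|u|$ for $|u|\ge v$ and $\cE(u)>|u|$ for $|u|<v$. As $\varepsilon\downarrow0$,
\begin{equation}\label{eq:tension}
\cE(v-\varepsilon)=v-\varepsilon+\frac{(p+1)(p^2+1)^2}{16p^2(p-1)}\,\varepsilon^2+O\big(\varepsilon^{5/2}\log(1/\varepsilon)\big).
\end{equation}
In particular, $\cE$ is differentiable at $v$, with $\cE(v)=v$ and $\cE'(v)=1$.
\end{theorem}

The coefficient of $\varepsilon^2$ is $1/(4\kappa^2)$. For qubits, $v=\frac35$ and the coefficient is $\frac{75}{64}\approx1.172$. The tension computed from the averaged purity \cite{NVH,ZN} has coefficient $1/(2\sigma^2\log p)$, which is about $1.127$ for qubits and is strictly smaller than $1/(4\kappa^2)$ for every $p$. Thus the averaged purity misses the typical entropy already at second order.

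\medskip
\noindent\textbf{Organization of the paper.} Section~\ref{sec:outline} describes the argument and states the intermediate results. The lemmas leading to the last passage representation are proved in Section~\ref{sec:prel}, and the Brownian model is analyzed in Section~\ref{sec:brown}. Sections~\ref{sec:fluct} and~\ref{sec:tension} prove Theorems~\ref{thm:1} and~\ref{thm:2}.

\section{Outline of the proofs of Theorem~\ref{thm:1} and Theorem~\ref{thm:2}}\label{sec:outline}

We first pass to linear algebra. Up to phases, Pauli operators of finite support are indexed by $V:=\bigoplus_{\Z+1/2}\F_p^2$. Conjugation by a uniform Clifford gate acts on the coordinates of its two sites as a uniform element of $\Sp_4(\F_p)$. Let $T_t:V\to V$ be the linear map induced by the first $t$ layers. Let $V_{<x}$ be the subspace of vectors supported to the left of $x$, and let $\Pi_{>x}$ be the projection on the sites to the right of $x$. Define
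\[
R(t,x):=\dim\big(\Pi_{>x}T_tV_{<0}\big),\qquad x\in\Z .
\]

\begin{lemma}\label{lem:rank}
For all $t\in\N_0$ and $x\in\Z$, we have $S(t,x)=x+R(t,x)$.
\end{lemma}

Put $R(t,x-1)-R(t,x)\in\{0,1,2\}$ particles at the site $x-\frac12$, and list their positions as $z_1(t)\ge z_2(t)\ge\cdots$. Then
\begin{equation}\label{eq:dual}
R(t,x)\ge k\quad\Longleftrightarrow\quad z_k(t)>x .
\end{equation}
These particles are the stabilizer endpoints of \cite{NRVH}, where their motion is likened to an asymmetric exclusion process. Let $\hat z_j(t)\in\Z$ be the center of the gate of layer $t+1$ that contains $z_j(t)$. The \emph{lag} of the $j$-th particle is
\[
y_j(t):=vt-\hat z_j(t).
\]
Processes indexed by integer times are extended to real times as right-continuous step functions.

A sequence $f=(f_j)_{j\in\N}$ of c\`adl\`ag functions is \emph{tempered} if, for each $t$, $\sup_{[0,t]}|f_j|$ grows at most polynomially in $j$. We call a triple $(y,M,\ell)$ of tempered sequences a \emph{reflected system} if, with $\ell_0:=0$, the following hold for all $j\in\N$:
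\begin{enumerate}
\item[(R1)] $y_j=y_j(0)+M_j+p\,\ell_{j-1}-\ell_j$, and $M_j(0)=\ell_j(0)=0$;
\item[(R2)] $y_j\le y_{j+1}$, $\;0\le y_1(0)\le2$, and $y_{j+1}(0)-y_j(0)\le2$;
\item[(R3)] $\ell_j$ is nondecreasing, and $d\ell_j$ is carried by $\{s:y_{j+1}(s)-y_j(s)\le2\}$.
\end{enumerate}

When two particles meet in a gate, the law of their next steps is not determined by their positions. The next lemma shows that the ratio of the mean pushes they receive is nevertheless always $p$.

\begin{lemma}\label{lem:system}
The lags belong to a reflected system $(y,M,\ell)$ in which each $M_j$ is a martingale for the filtration of the layers, with increments bounded by $2$, and
\begin{equation}\label{eq:push}
c\,\one_{\{y_j(m)=y_{j+1}(m)\}}\le\ell_j(m+1)-\ell_j(m)\le C\,\one_{\{y_j(m)=y_{j+1}(m)\}},\qquad j\in\N,\ m\in\N_0 .
\end{equation}
\end{lemma}

We next define the last passage problem. Let $J=(J_n)$ be a random walk that steps down by one with probability $\frac p{p+1}$ and up by one otherwise. It is stopped at the time $N$ of its first visit to $0$. We write $\bE_k$ for the expectation over this walk alone, started at $k\in\N_0$. The variable $N$ has moments of all orders, and
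\begin{equation}\label{eq:N}
\bE_kN=k\,\frac{p+1}{p-1}\le3k .
\end{equation}
A \emph{time sequence} is a list $t=s_0\ge s_1\ge\dots\ge s_N\ge s_{N+1}=0$. Together with $J$, it describes a path that stays at level $J_n$ during $(s_{n+1},s_n]$. A \emph{schedule} is a choice of time sequence for each $J$ such that $s_{n+1}$ depends only on $J_0,\dots,J_n$. In other words, the time of each jump is chosen before its direction is revealed. For tempered $f$, set
\[
\bar f_j:=\sum_{r\ge1}p^{-r}f_{j+r}\quad(j\in\N_0),\qquad
H(f;J,s):=\sum_{n=0}^N\big[\bar f_{J_n}(s_n)-\bar f_{J_n}(s_{n+1})\big],
\]
and
\[
L(t,k;f):=\sup_{\text{schedules}}\bE_kH(f;J,s),\qquad
\|f\|_{t,k}:=\bE_k\sup_{\text{time sequences}}|H(f;J,s)| .
\]
Directly from these definitions, $p\bar f_{j-1}-\bar f_j=f_j$ and
\begin{equation}\label{eq:lip}
|L(t,k;f)-L(t,k;f')|\le\|f-f'\|_{t,k}\le\sum_{j\ge1}a_{k,j}\sup_{[0,t]}|f_j-f_j'| .
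\end{equation}
Here $a_{k,j}:=2\,\bE_k\sum_{n\le N}p^{J_n-j}\one_{\{j>J_n\}}$, so that $\sum_ja_{k,j}\le2(3k+1)$. We write $f^{+r}:=(f_{j+r})_{j\in\N}$.

\begin{lemma}\label{lem:lpp}
Let $(y,M,\ell)$ be a reflected system. For all $t\geq0$ and $k\in\N_0$,
\begin{equation}\label{eq:lpp}
0\le\bar y_k(t)-L(t,k;M)\le5k+4 .
\end{equation}
Moreover, for every schedule and every $r\in\N_0$,
\begin{equation}\label{eq:budget}
\bE_k\sum_{n=0}^N\big[\ell_{J_n+r}(s_n)-\ell_{J_n+r}(s_{n+1})\big]\le\|M\|_{t,k+r}+\|M^{+r}\|_{t,k}+5(k+r)+4 .
\end{equation}
\end{lemma}

One can view \eqref{eq:lpp} as an iterated form of the fixed point equation of Harrison and Reiman \cite{HR} for oblique reflection. Since $y_k=p\bar y_{k-1}-\bar y_k$, the natural Brownian model for the $k$-th lag is
\[
D(t,k):=pL(t,k-1;B)-L(t,k;B),
\]
where $B=(B_j)_{j\in\N}$ are independent standard Brownian motions. Formally, $p=\infty$ gives the Brownian last passage time used in \cite{GRSZ}. Put $G_k:=\sqrt{\frac{p+1}{p-1}}\,D(1,k)$. By scaling,
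\begin{equation}\label{eq:scaling}
\sigma D(t,k)\overset d=\kappa\sqrt t\,G_k .
\end{equation}

\begin{theorem}\label{thm:brown}
The variables $G_k$ have the following properties.
\begin{enumerate}
\item[A.] $k^{1/6}(G_k-2\sqrt k)\tod\TW$ as $k\to\infty$.
\item[B.] Each $G_k$ has a continuous distribution function. For each $\beta\in\R$ there is an $\N_0$-valued variable $\xi_\beta$ with $\P(\xi_\beta\ge k)=\P(G_k\le\beta)$ for all $k\in\N$, and its law is determined by \eqref{eq:xi}.
\end{enumerate}
\end{theorem}

We deduce this from an identity of Borodin and Olshanski \cite{BO} for the asymmetric simple exclusion process (ASEP), which is also a reflected system. The limit laws themselves are not new: they describe the leading particles of ASEP \cite{TW09,BO}. Brownian particles with asymmetric collisions were obtained as limits of jump processes in \cite{KPS}, and Sasamoto and Spohn \cite{SS} found Tracy--Widom fluctuations for them from half-Poisson initial data.

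Both main theorems follow from Theorem~\ref{thm:brown} and the next estimate. Let
\[
\Lambda=\Lambda(t,k):=1+\log(1+t/k).
\]

\begin{theorem}\label{thm:comp}
For all integers $1\le k\le t$, the circuit and $B$ can be coupled so that
\[
\E\,\big|vt-z_k(t)-\sigma D(t,k)\big|\le Ck^{3/4}t^{1/4}\Lambda .
\]
\end{theorem}

The bound involves $\log(t/k)$ and not $\log t$. This is what lets us take $k$ proportional to $t$ in the proof of Theorem~\ref{thm:2}.

We prove Theorem~\ref{thm:comp} by changing the noise twice. Let $b:=1/(p^2+1)$, so that $v=1-2b$. Let $W=(W_j)_{j\in\N}$ be independent random walks from $0$ whose steps equal $v+1$ with probability $b$ and $v-1$ otherwise. The steps are centered and have variance $\sigma^2$.

\begin{proposition}\label{prop:1}
The circuit and $W$ can be coupled so that, for all integers $1\le k\le t$ and $k'\in\{k-1,k\}$,
\[
\E\,|L(t,k';M)-L(t,k';W)|\le Ck^{3/4}t^{1/4}\Lambda .
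\]
\end{proposition}

\begin{proposition}\label{prop:2}
For all integers $1\le k\le t$, we can couple $W$ and $B$ so that, for both $k'\in\{k-1,k\}$,
\[
\E\,\|W-\sigma B\|_{t,k'}\le Ck^{3/4}t^{1/4}\Lambda .
\]
\end{proposition}

The exponents arise as follows, ignoring logarithms. The increments of $M$ and $W$ differ only at collisions. By \eqref{eq:push} and \eqref{eq:budget}, a schedule meets about $\sqrt{tk}$ collisions, so its error is of order $(tk)^{1/4}$. Optimizing over about $k$ jump times costs a further factor $\sqrt k$.

\section{Preliminaries for the proof of Theorem~\ref{thm:1}}\label{sec:prel}

In this section we prove Lemmas~\ref{lem:rank}, \ref{lem:system} and~\ref{lem:lpp}, and we record a maximal inequality.

\subsection{Proof of Lemma~\ref{lem:rank}}\label{sec:rank}

We use the standard formula for stabilizer entropies \cite{Fattal}. Suppose a subsystem of a pure stabilizer state has $a$ qudits, and the stabilizers supported in it form a group of order $p^e$. The reduced state is $p^{-a}$ times the sum of the elements of this group, hence a normalized projection of rank $p^{a-e}$. All its entropies in base $p$ therefore equal $a-e$.

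Our subsystem has $a=n+(n+x)$ qudits. Let $U$ be the circuit truncated to $(-n,n)$ and let $T$ be its linear map. The stabilizers of the state are the operators $\overline{P_w}\otimes UP_wU^*$, where $P_w$ is the Pauli operator indexed by a vector $w$ supported in $(-n,n)$. Such a stabilizer is supported in the subsystem exactly when $w\in V_{<0}$ and $\Pi_{>x}Tw=0$. Thus $e=2n-R'$, where $R'$ is the rank of the block of $T$ from the sites left of $0$ to the sites right of $x$.

Each layer moves supports by at most one site. The nonzero entries of this block therefore involve only sites in $(x-t,t)$ and the gates that touch them. None of these gates is removed by the truncation, so $R'=R(t,x)$ and $a-e=x+R(t,x)$. \qed

\subsection{Proof of Lemma~\ref{lem:system}}

Condition on the first $m$ layers, and let $g\in\Sp_4(\F_p)$ be the gate of layer $m+1$ centered at $x$. Consider the subspace
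\[
P:=\big\{(w_{x-1/2},w_{x+1/2}):w\in T_mV_{<0}\cap V_{<x+1}\big\}\subseteq\F_p^2\oplus\F_p^2 .
\]
Its dimension is $r:=R(m,x-1)-R(m,x+1)$, the number of particles in the gate. Their labels are $j_0+1,\dots,j_0+r$, where $j_0:=R(m,x+1)$.

No gate of this layer crosses the cuts $x\pm1$. Hence $R(m+1,x\pm1)=R(m,x\pm1)$, the same particles occupy the two sites afterwards, and $P$ is replaced by $gP$. The number of particles that end at the left site is
\[
d:=\dim\big(gP\cap(\F_p^2\oplus0)\big).
\]
So $\hat z_j$ decreases by one for the last $d$ labels and increases by one for the others. Particle $j_0+i$ moves left with probability
\[
\pi_i:=\P(d\ge r-i+1),
\]
which is nondecreasing in $i$.

The group $\Sp_4(\F_p)$ is transitive on nonzero vectors. Each nonzero vector of $P$ is therefore sent into $\F_p^2\oplus0$ with probability $(p^2-1)/(p^4-1)=b$, and $\E(p^d-1)=b(p^r-1)$. This is the one-gate identity behind the heat equation for the averaged purity. Since $p^d-1=(p-1)\sum_{i=1}^rp^{r-i}\one_{\{d\ge r-i+1\}}$, it can be rewritten as
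\begin{equation}\label{eq:balance}
\sum_{i=1}^rp^{-i}(b-\pi_i)=0 .
\end{equation}
Set $\nu_i:=\sum_{l=1}^ip^{i-l}(b-\pi_l)$ for $0\le i\le r$. Then
\begin{equation}\label{eq:nu}
\nu_0=\nu_r=0,\qquad \pi_i-b=p\nu_{i-1}-\nu_i .
\end{equation}

We claim that $\nu_i>0$ for $0<i<r$. We first check that $\pi_r-\pi_1=\P(0<d<r)$ is positive when $r\ge2$. If $r\in\{3,4\}$, then $r-2\le d\le2$ and there is nothing to prove. If $r=2$, let $e_1,f_1$ and $e_2,f_2$ be symplectic bases of the left and right sites. By Witt's theorem, some $g$ maps $P$ onto $\mathrm{span}(e_1,e_2)$ if $P$ is isotropic, and onto $\mathrm{span}(e_1,f_1+e_2)$ if it is not. In both cases $d=1$ for this $g$.

Thus $b-\pi_l$ is nonincreasing in $l$ and not constant, and \eqref{eq:balance} forces $b-\pi_1>0$. Let $0<i<r$. If $b-\pi_i\ge0$, all terms in the sum defining $\nu_i$ are nonnegative and the first is positive. Otherwise $\nu_i=-\sum_{l>i}p^{i-l}(b-\pi_l)>0$. This proves the claim. There are finitely many subspaces $P$, so in fact $c\le\nu_i\le C$ for $0<i<r$.

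Now put $\ell_j(0):=0$ and, in every gate, $\ell_{j_0+i}(m+1)-\ell_{j_0+i}(m):=2\nu_i$ for $1\le i\le r$. Two consecutive particles share a gate exactly when their lags are equal, so \eqref{eq:push} holds. The conditional mean of $y_{j_0+i}(m+1)-y_{j_0+i}(m)$ is $v-(1-2\pi_i)=2(\pi_i-b)$. By \eqref{eq:nu}, the process $M_j$ defined by (R1) is the martingale part of $y_j$, and its increments are bounded by $2$.

Property (R2) holds because $y_j(0)=2\lceil j/4\rceil-1$. Property (R3) holds because two equal lags differ by at most $2$ one step later. Finally, $y$, $M$ and $\ell$ have uniformly bounded increments, so they are tempered. \qed

\subsection{Proof of Lemma~\ref{lem:lpp}}

When (R1) is summed with geometric weights, the terms in $\ell$ telescope, and we obtain
\begin{equation}\label{eq:bar1}
\bar y_j=\bar y_j(0)+\bar M_j+\ell_j,\qquad j\in\N_0 .
\end{equation}
The relation $p\bar y_{j-1}-\bar y_j=y_j$ gives
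\begin{equation}\label{eq:bar2}
\bar y_j-\frac{p\,\bar y_{j-1}+\bar y_{j+1}}{p+1}=\frac{y_{j+1}-y_j}{p+1}=:\delta_j\ge0,\qquad j\in\N .
\end{equation}
Fix a schedule and $r\in\N_0$. For each realization of $J$,
\[
\bar y_{k+r}(t)-\bar y_r(0)=\sum_{n=0}^N\big[\bar y_{J_n+r}(s_n)-\bar y_{J_n+r}(s_{n+1})\big]+\sum_{n=0}^{N-1}\big[\bar y_{J_n+r}(s_{n+1})-\bar y_{J_{n+1}+r}(s_{n+1})\big].
\]
Both sums are absolutely integrable under $\bE_k$, because $y$ is tempered and $J_n\le k+N$. In the first sum we use \eqref{eq:bar1}. In the second we condition the $n$-th term on $J_0,\dots,J_n$, which determine $s_{n+1}$, and use \eqref{eq:bar2}. The result is
\begin{equation}\label{eq:identity}
\begin{split}
\bar y_{k+r}(t)=\bar y_r(0)&+\bE_kH(M^{+r};J,s)\\
&+\bE_k\sum_{n=0}^N\big[\ell_{J_n+r}(s_n)-\ell_{J_n+r}(s_{n+1})\big]+\bE_k\sum_{n=0}^{N-1}\delta_{J_n+r}(s_{n+1}).
\end{split}
\end{equation}
All terms on the right, except the one containing $H$, are nonnegative. Taking $r=0$ gives the lower bound in \eqref{eq:lpp}.

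For the upper bound we build a schedule recursively. Given $J_n=j\ge1$ and $s_n$, let
\[
A:=\{s\in[0,s_n]:y_{j+1}(s)-y_j(s)\le2\}.
\]
This set contains $0$ and carries the restriction of $d\ell_j$ to $[0,s_n]$. We can therefore choose $s_{n+1}\in A$ with $\ell_j(s_n)-\ell_j(s_{n+1})\le1$: take the maximum of $A$ if there is one, and a point of $A$ close to its supremum otherwise. For this choice $\delta_j(s_{n+1})\le\frac23$. Also $\ell_0=0$ and $\bar y_0(0)\le\sum_j2jp^{-j}\le4$. Hence \eqref{eq:identity} and \eqref{eq:N} give
\[
\bar y_k(t)\le4+L(t,k;M)+\tfrac53\cdot3k .
\]

Finally, by \eqref{eq:identity}, the left side of \eqref{eq:budget} is at most $\bar y_{k+r}(t)+\|M^{+r}\|_{t,k}$. Applying \eqref{eq:lpp} at level $k+r$ completes the proof. \qed

\subsection{A maximal inequality}

\begin{lemma}\label{lem:max}
Let $t,k\in\N$, $N\in\N_0$, $\theta>0$ and $A\ge0$. Let $(X_s)$ be random variables indexed by the integer time sequences $t=s_0\ge\dots\ge s_{N+1}=0$. If $\E e^{\theta X_s}\le2e^A$ for every $s$, then
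\[
\E\max_sX_s\le\frac{A+2(N+k)\Lambda(t,k)}\theta .
\]
In particular, if $\E e^{\theta X_s}\le e^{\theta^2w}$ for all $s$ and all $\theta\in\R$, then $\E\max_s|X_s|\le C\sqrt{w(N+k)\Lambda(t,k)}$.
\end{lemma}

\begin{proof}
There are $\binom{t+N}N\le e^{\psi(N)}$ sequences, where $\psi(N):=N(1+\log(1+t/N))$ and $\psi(0):=0$. If $N\ge k$, then $\psi(N)\le N\Lambda$. If $N\le k$, then $\psi(N)\le\psi(k)=k\Lambda$, as $\psi$ is increasing. The first bound now follows from Jensen's inequality, $\theta\,\E\max_sX_s\le\log\sum_s\E e^{\theta X_s}$. For the second, apply the first to $|X_s|$ and optimize over $\theta$.
\end{proof}

\section{The Brownian model: proof of Theorem~\ref{thm:brown}}\label{sec:brown}

Let $\tau:=1/p$. Consider ASEP with right jump rate $1$ and left jump rate $\tau$, with particles $X_1>X_2>\cdots$ started from $X_j(0)=-j$. Let $\mathfrak h(t,x):=\#\{j:X_j(t)\ge x\}$. We use the following result.

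\begin{theorem}[{\cite[Theorem 1.1]{BO}}]\label{thm:BO}
Let $t>0$ and $x\in\N_0$. Let $(P_m)_{m\ge0}$ be the orthonormal polynomials of the measure $\Gamma_x(ds):=s^xe^{-s}ds/x!$ on $(0,\infty)$. Let $Z$ be the determinantal process on $\N_0$ with kernel $\int_{(1-\tau)t}^\infty P_mP_n\,d\Gamma_x$. Then, for all $\zeta>0$,
\[
\E\prod_{i\ge\mathfrak h(t,x)}\frac1{1+\zeta\tau^i}=\E\prod_{i\in Z}\frac1{1+\zeta\tau^i}.
\]
\end{theorem}

\subsection{The leading particles of ASEP}

In this subsection only, $y,M,\ell,W$ refer to ASEP. Let $Q_j^+$ and $Q_j^-$ be the Poisson clocks of particle $j$, with rates $1$ and $\tau$. Set
\[
y_j(s):=(1-\tau)s-X_j(s),\qquad W_j(s):=(1-\tau)s-Q_j^+(s)+Q_j^-(s),
\]
and let $\ell_j(s)$ be $\tau$ times the time in $[0,s]$ during which $X_j-X_{j+1}=1$. The numbers of blocked right and left jumps of particle $j$ have compensators $p\ell_{j-1}$ and $\ell_j$. Hence (R1) holds with a martingale $M_j$ for which $M_j-W_j$ has predictable bracket $p\ell_{j-1}+\ell_j$. Doob's inequality gives
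\begin{equation}\label{eq:doob}
\E\sup_{[0,t]}|M_j-W_j|^2\le4\,\E\big[p\ell_{j-1}(t)+\ell_j(t)\big]\le8t,\qquad\E\sup_{[0,t]}|M_j|^2\le Ct .
\end{equation}
By the Borel--Cantelli lemma, all these sequences are almost surely tempered. Properties (R2) and (R3) are clear, so Lemma~\ref{lem:lpp} applies.

From \eqref{eq:bar1} and \eqref{eq:lpp} we get $\ell_j(t)\le L(t,j;M)+|\bar M_j(t)|+5j+4$. Together with \eqref{eq:lip} and \eqref{eq:doob}, this shows that $\E\ell_j(t)=O(\sqrt t)$ for each fixed $j$. Returning to \eqref{eq:doob}, we see that $t^{-1/2}\,\E\sup_{[0,t]}|M_j-W_j|$ tends to $0$ for each $j$, and is bounded uniformly in $j$.

By Donsker's theorem and uniform integrability, for each $t$ we can couple $W$ and $B$, with i.i.d.\ pairs $(W_j,B_j)$, so that $\E\sup_{[0,t]}|W_j-\sqrt{1+\tau}\,B_j|=o(\sqrt t)$. Now \eqref{eq:lip} and dominated convergence give, for fixed $k$,
\[
\E\,|L(t,k;M)-\sqrt{1+\tau}\,L(t,k;B)|=o(\sqrt t).
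\]
Using \eqref{eq:lpp} and $y_k=p\bar y_{k-1}-\bar y_k$, we conclude that
\begin{equation}\label{eq:asep}
\frac{(1-\tau)t-X_k(t)}{\sqrt{(1-\tau)t}}\tod\sqrt{\frac{1+\tau}{1-\tau}}\,D(1,k)=G_k .
\end{equation}

\subsection{Conclusion of the proof of Theorem~\ref{thm:brown}}

Fix $\zeta>0$. For $Z\subseteq\N_0$, let $\Phi_\zeta(Z):=\prod_{i\in Z}(1+\zeta\tau^i)^{-1}$, and let $F(n):=\Phi_\zeta(\{n,n+1,\dots\})$. Take $t':=(1-\tau)t$ and $x:=\lfloor t'-\beta\sqrt{t'}\rfloor$, and let $t\to\infty$ in Theorem~\ref{thm:BO}.

The image of $\Gamma_x$ under $s\mapsto(s-x)/\sqrt x$ converges to $\mu$ with all its moments, and $(t'-x)/\sqrt x\to\beta$. If all polynomials are given positive leading coefficients, which does not affect the point processes, each entry of the kernel therefore converges to that of $K_\beta$. The expectation $\E\Phi_\zeta(Z\cap[0,n))$ is a polynomial in finitely many entries, and it differs from $\E\Phi_\zeta(Z)$ by at most $2\zeta\tau^n$. It follows that $\E\Phi_\zeta(Z)\to\E\Phi_\zeta(Z_\beta)$, and also that this limit is continuous in $\beta$.

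If $\beta$ is not an atom of any $G_k$, then \eqref{eq:asep} gives $\P(\mathfrak h(t,x)\ge k)\to\P(G_k\le\beta)$ for every $k$. For such $\beta$ we obtain
\begin{equation}\label{eq:limitid}
F(0)+\sum_{k\ge1}\big(F(k)-F(k-1)\big)\,\P(G_k\le\beta)=\E\Phi_\zeta(Z_\beta).
\end{equation}
The coefficients on the left are positive and the right side is continuous. Hence no $G_k$ has an atom, and \eqref{eq:limitid} holds for all $\beta$. The numbers $\P(G_k\le\beta)$ are nonincreasing in $k$, being limits of tail probabilities. They define a variable $\xi_\beta\in\N_0\cup\{\infty\}$, and \eqref{eq:limitid} is precisely \eqref{eq:xi}. Expanding \eqref{eq:xi} in powers of $\zeta$ gives all moments of $\tau^{\xi_\beta}\in[0,1]$, so it determines the law.

Next, for $k,l\in\N$ and any $Z\subseteq\N_0$,
\[
\one_{\{\min Z\ge k+l\}}-2p^{-l}\le\Phi_{p^k}(Z)\le\one_{\{\min Z\ge k-l\}}+p^{-l}.
\]
By Andr\'eief's identity,
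\[
\P(\min Z_\beta\ge k)=\det\Big(\int_{-\infty}^\beta\phi_m\phi_n\,d\mu\Big)_{0\le m,n<k}=\P(\lambda^{\max}_k\le\beta).
\]
Applying \eqref{eq:xi} with $\zeta=p^{k+l}$ and with $\zeta=p^{k-l}$, we find for $k>2l$ that
\[
\P(\lambda^{\max}_{k+2l}\le\beta)-3p^{-l}\le\P(G_k\le\beta)\le\P(\lambda^{\max}_{k-2l}\le\beta)+3p^{-l}.
\]
Let $k\to\infty$ and then $l\to\infty$. With $\beta$ fixed, this shows that $\xi_\beta$ is almost surely finite, which completes B. With $\beta=2\sqrt k+sk^{-1/6}$ and \eqref{eq:TW}, it proves A. \qed

\section{Fluctuations of the entropy: proof of Theorem~\ref{thm:1}}\label{sec:fluct}

We return to the circuit. We prove Propositions~\ref{prop:1} and~\ref{prop:2}, and then deduce Theorems~\ref{thm:comp} and~\ref{thm:1}.

Write $\Delta f(m):=f(m)-f(m-1)$. Given $J$ and an integer time sequence $s$, let $j(m)$ be the level of the path during $(m-1,m]$. Then
\begin{equation}\label{eq:Hsum}
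H(f;J,s)=\sum_{m=1}^t\sum_{r\ge1}p^{-r}\Delta f_{j(m)+r}(m).
\end{equation}
For the step functions $M$, $W$ and $\ell$, nothing changes when a time sequence is rounded down to integers. Rounding also maps schedules to schedules.

\subsection{Proof of Proposition~\ref{prop:1}}

Let $I_j(m)$ be the indicator that particle $j$ shares its gate of layer $m$ with another particle. It is determined by the first $m-1$ layers. If $I_j(m)=0$, set $\Delta W_j(m):=\Delta y_j(m)$. Otherwise, let $\Delta W_j(m)$ be a new independent variable with the required step law. We add these variables to the filtration at time $m$, and each $M_j$ remains a martingale.

A particle that is alone in its gate moves left with probability $b$, by \eqref{eq:balance} with $r=1$. Different such particles use different gates. Hence, given the past, the variables $(\Delta W_j(m))_{j\in\N}$ are i.i.d.\ with the required law, and $W$ is a sequence of independent walks. By \eqref{eq:push} and (R1),
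\begin{equation}\label{eq:I}
|\Delta(M_j-W_j)(m)|\le4I_j(m),\qquad I_j(m)\le C\big(\Delta\ell_{j-1}(m)+\Delta\ell_j(m)\big).
\end{equation}

Fix $J$ and an integer time sequence $s$, and define
\[
q(m):=\sum_{r\ge1}p^{-r}I_{j(m)+r}(m)\in[0,1],\qquad Q(J,s):=\sum_{m=1}^tq(m).
\]
By \eqref{eq:Hsum} and \eqref{eq:I}, $H(M-W;J,s)$ is a sum of martingale differences, the $m$-th of which is bounded by the predictable quantity $4q(m)$. Hoeffding's lemma and $q(m)^2\le q(m)$ give, for $\theta>0$,
\[
\E\exp\big(\theta|H(M-W;J,s)|-8\theta^2Q(J,s)\big)\le2 .
\]
Let $\Xi(J):=\max_s\{|H(M-W;J,s)|-8\theta Q(J,s)\}$. By Lemma~\ref{lem:max}, $\E\,\Xi(J)\le2(N+k)\Lambda/\theta$. Moreover,
\begin{equation}\label{eq:split}
|L(t,k';M)-L(t,k';W)|\le\bE_{k'}\Xi(J)+8\theta\sup_{\text{integer schedules}}\bE_{k'}Q(J,s).
\end{equation}

It remains to bound the supremum. The second inequality in \eqref{eq:I} gives
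\[
Q(J,s)\le C\sum_{r\ge0}p^{-r}\sum_{n=0}^N\big[\ell_{J_n+r}(s_n)-\ell_{J_n+r}(s_{n+1})\big].
\]
By \eqref{eq:budget}, the supremum in \eqref{eq:split} is therefore at most
\[
Q^*:=C\sum_{r\ge0}p^{-r}\big(\|M\|_{t,k'+r}+\|M^{+r}\|_{t,k'}+k+r\big).
\]
For any fixed $J$, $s$ and $r$, the variable $H(M^{+r};J,s)$ is a sum of $t$ martingale differences bounded by $2$. Hoeffding's lemma and Lemma~\ref{lem:max} give
\[
\E\max_s|H(M^{+r};J,s)|\le C\sqrt{t(N+k)\Lambda}.
\]
By \eqref{eq:N} and Jensen's inequality, both norms in the $r$-th term of $Q^*$ have mean at most $C\sqrt{t(k+r)\Lambda}$. As $k\le t$, we get $\E Q^*\le C\sqrt{tk\Lambda}$. Taking expectations in \eqref{eq:split} yields
\[
\E\,|L(t,k';M)-L(t,k';W)|\le C\big(k\Lambda/\theta+\theta\sqrt{tk\Lambda}\big).
\]
The choice $\theta=(k/t)^{1/4}$ proves the proposition. \qed

\subsection{Proof of Proposition~\ref{prop:2}}

We use the theorem of Koml\'os, Major and Tusn\'ady \cite[Theorem~1]{KMT}: for every $h\in\N$, one can couple $W_1$ and $B_1$ on $[0,h]$ so that
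\[
\P\Big(\max_{m=1,\dots,h}|W_1(m)-\sigma B_1(m)|>C\log h+z\Big)\le Ce^{-cz},\qquad z>0 .
\]
The endpoint error $\eta:=W_1(h)-\sigma B_1(h)$ is then centered, with subexponential norm at most $C(1+\log h)$. Take $h:=\lceil\Lambda\sqrt{t/k}\,\rceil$. Then $1+\log h\le C\Lambda$, and so
\begin{equation}\label{eq:subexp}
\E e^{\theta\eta}\le e^{C\theta^2\Lambda^2}\qquad\text{for }|\theta|\le c/\Lambda .
\end{equation}
Divide the time axis into blocks of length $h$. Build $W$ and $B$ from independent copies of this coupling, one for each label and each block.

\medskip
\emph{Integer times.} Fix $J$ and an integer time sequence $s$. By \eqref{eq:Hsum}, $H(W-\sigma B;J,s)$ is a sum of independent contributions, one from each block that meets $(0,t)$.

At most $N+1$ of these blocks contain one of $s_0,\dots,s_N$ in their interior. The contribution of such a block is the difference of two variables. One is a sum of at most $h$ independent centered terms bounded by $2$, and the other is a centered Gaussian of variance at most $h$. By the Cauchy--Schwarz inequality, its moment generating function is at most $e^{C\theta^2h}$.

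On each of the other blocks, of which there are at most $t/h$, the level is constant. The contribution is then $\sum_{r\ge1}p^{-r}\eta_r$, with independent copies $\eta_r$ of $\eta$, and it also satisfies \eqref{eq:subexp}. Thus, for $|\theta|\le c/\Lambda$,
\[
\log\E e^{\theta H(W-\sigma B;J,s)}\le C\theta^2\big((N+1)h+\Lambda^2t/h\big)\le C\theta^2(N+k)\Lambda\sqrt{t/k}.
\]
Since $(k/t)^{1/4}\Lambda$ is bounded for $k\le t$, we may take $\theta=\pm c'(k/t)^{1/4}$ with a small constant $c'$. Lemma~\ref{lem:max} gives
\begin{equation}\label{eq:integer}
\E\max_{s\text{ integer}}|H(W-\sigma B;J,s)|\le C(N+k)(t/k)^{1/4}\Lambda .
\end{equation}

\emph{Rounding.} For a real time sequence $s$, let $s^{(i)}:=2^{-i}\lfloor2^is\rfloor$, coordinate by coordinate. The paths given by $s^{(i)}$ and $s^{(i+1)}$ are at different levels for a total time of at most $N2^{-i}$. Hence $H(B;J,s^{(i+1)})-H(B;J,s^{(i)})$ is a centered Gaussian of variance at most $2N2^{-i}$. It depends on $s$ only through the integer sequence $2^{i+1}s^{(i+1)}$.

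We apply Lemma~\ref{lem:max} with $2^{i+1}t$ in place of $t$, noting that $\Lambda(2^{i+1}t,k)\le\Lambda+i+1$. Summing over $i$ and using the continuity of the functions $\bar B_j$, we obtain
\begin{equation}\label{eq:round}
\E\sup_s|H(B;J,s)-H(B;J,s^{(0)})|\le C(N+k)\sum_{i\ge0}\sqrt{2^{-i}(\Lambda+i+1)}\le C(N+k)\Lambda .
\end{equation}
Finally, $H(W;J,s)=H(W;J,s^{(0)})$. The proposition follows by adding \eqref{eq:integer} and \eqref{eq:round}, averaging over $J$, and using \eqref{eq:N}. \qed

\subsection{Conclusion of the proof of Theorem~\ref{thm:1}}

Join the couplings of Propositions~\ref{prop:1} and~\ref{prop:2} along their common marginal $W$. By \eqref{eq:lpp}, \eqref{eq:lip} and $k\le k^{3/4}t^{1/4}$,
\[
\E\,|\bar y_{k'}(t)-\sigma L(t,k';B)|\le Ck^{3/4}t^{1/4}\Lambda,\qquad k'\in\{k-1,k\}.
\]
Since $y_k=p\bar y_{k-1}-\bar y_k$ and $|z_k-\hat z_k|=\frac12$, this proves Theorem~\ref{thm:comp}.

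Let $Y(t,k):=(vt-z_k(t))/(\kappa\sqrt t)$. By Lemma~\ref{lem:rank} and \eqref{eq:dual},
\begin{equation}\label{eq:event}
\{S(t,x(t))-x(t)\ge k\}=\{Y(t,k)<\beta(t)\}.
\end{equation}
By Theorem~\ref{thm:comp} and \eqref{eq:scaling}, for $k\le t$ there is a coupling in which
\begin{equation}\label{eq:final}
\E\,|Y(t,k)-G_k|\le Ck^{3/4}t^{-1/4}\Lambda(t,k).
\end{equation}

For (i), fix $s\in\R$ and take $k:=\lceil\alpha(t)-s\alpha(t)^{1/3}\rceil$. The event in \eqref{eq:event} is then the event that the variable in (i) is at most $s$. Since $\beta(t)=2\sqrt{\alpha(t)}$ for large $t$, we have $k^{1/6}(\beta(t)-2\sqrt k)\to s$. The hypothesis on $\alpha$ gives $k^{11/12}t^{-1/4}\log t\to0$, so the right side of \eqref{eq:final} is $o(k^{-1/6})$. By Theorem~\ref{thm:brown}A, $k^{1/6}(Y(t,k)-2\sqrt k)\tod\TW$. The probability of the event therefore converges to $\P(\TW\le s)$.

For (ii), fix $k$. Then $Y(t,k)\tod G_k$ by \eqref{eq:final}. By Theorem~\ref{thm:brown}B, the probability of the event in \eqref{eq:event} converges to $\P(G_k\le\beta)=\P(\xi_\beta\ge k)$.

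For (iii), take $k:=\lceil a\,\alpha(t)\rceil$ with $a>0$ fixed. Since $k=o(t)$, the right side of \eqref{eq:final} is $o(\sqrt k)$. Theorem~\ref{thm:brown}A then gives $Y(t,k)/\beta(t)\to\sqrt a$ in probability. The probability of the event in \eqref{eq:event} thus tends to $1$ if $a<1$ and to $0$ if $a>1$. \qed

\section{The line tension: proof of Theorem~\ref{thm:2}}\label{sec:tension}

\subsection{Existence of the limit}

For integers $0\le t_1\le t_2$, let $R(t_1,x_1;t_2,x_2)$ be the rank of $\Pi_{>x_2}T_{t_2}T_{t_1}^{-1}$ on $V_{<x_1}$. Let $t_3\ge t_2$. Splitting a vector at time $t_2$ into its parts to the left and to the right of $x_2$ writes the block from $(t_1,x_1)$ to $(t_3,x_3)$ as a sum of two maps. One factors through the block from $(t_2,x_2)$ to $(t_3,x_3)$, and the other through the block from $(t_1,x_1)$ to $(t_2,x_2)$. Hence
\begin{equation}\label{eq:subadd}
R(t_1,x_1;t_3,x_3)\le R(t_1,x_1;t_2,x_2)+R(t_2,x_2;t_3,x_3).
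\end{equation}
The law of the gates is invariant and ergodic under any shift $(t,x)$ with even coordinates and $t>0$. For rational $u$, Kingman's theorem therefore shows that $R(t,ut)/t$ converges almost surely to a constant $\rho(u)$ along an arithmetic progression of times.

We have $0\le R(t,x-1)-R(t,x)\le2$. The proof of Lemma~\ref{lem:system} shows that $|R(t+1,x)-R(t,x)|\le4$. The convergence thus extends to all integer times and to all real $u$, in the form $R(t,\lfloor ut\rfloor)/t\to\rho(u)$. The function $\rho$ is nonnegative, nonincreasing and Lipschitz. Taking expectations in \eqref{eq:subadd} shows that it is midpoint convex, hence convex.

By Lemma~\ref{lem:rank}, the line tension exists and equals $\cE(u)=u+\rho(u)$. It is even, because the law of the circuit is invariant under reflection and complementary subsystems of a pure state have equal entropy.

\subsection{Expansion at the butterfly velocity}

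Fix $a\in(0,\frac12)$ and let $k:=\lceil at\rceil$. By Theorem~\ref{thm:brown}A and \eqref{eq:scaling}, $\sigma D(t,k)/t\to2\kappa\sqrt a$ in probability. Theorem~\ref{thm:comp} and Markov's inequality give a constant $C_0$, independent of $a$, such that for all large $t$
\[
\P\Big(\Big|\frac{z_k(t)}t-\big(v-2\kappa\sqrt a\big)\Big|\le\frac{e(a)}2\Big)\ge\frac12,\qquad e(a):=C_0\,a^{3/4}\log(1/a).
\]
The limit $\rho$ is deterministic, so this bound and \eqref{eq:dual} imply
\begin{equation}\label{eq:sandwich}
\rho\big(v-2\kappa\sqrt a+e(a)\big)\le a\le\rho\big(v-2\kappa\sqrt a-e(a)\big).
\end{equation}

For small $\varepsilon>0$, define $a_\pm$ by
\[
2\kappa\sqrt{a_\pm}=\varepsilon\pm K\varepsilon^{3/2}\log(1/\varepsilon).
\]
If the constant $K$ is large enough, then $e(a_\pm)\le K\varepsilon^{3/2}\log(1/\varepsilon)$ for all small $\varepsilon$. Since $\rho$ is nonincreasing, \eqref{eq:sandwich} gives $a_-\le\rho(v-\varepsilon)\le a_+$. Therefore
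\[
\rho(v-\varepsilon)=\frac{\varepsilon^2}{4\kappa^2}+O\big(\varepsilon^{5/2}\log(1/\varepsilon)\big),
\]
which is \eqref{eq:tension}. As $\rho$ is nonnegative and nonincreasing, this expansion also shows that $\rho=0$ on $[v,\infty)$ and $\rho>0$ on $(-\infty,v)$. The remaining assertions follow from $\cE(u)=u+\rho(u)$ and the evenness of $\cE$. \qed

\begin{thebibliography}{99}

\bibitem{BS} J.~Baik and T.~M. Suidan. A GUE central limit theorem and universality of directed first and last passage site percolation. \emph{Int. Math. Res. Not.}, 2005(6):325--337, 2005.

\bibitem{BM} T.~Bodineau and J.~Martin. A universality property for last-passage percolation paths close to the axis. \emph{Electron. Commun. Probab.}, 10:105--112, 2005.

\bibitem{BO} A.~Borodin and G.~Olshanski. The ASEP and determinantal point processes. \emph{Comm. Math. Phys.}, 353:853--903, 2017.

\bibitem{Fattal} D.~Fattal, T.~S. Cubitt, Y.~Yamamoto, S.~Bravyi and I.~L. Chuang. Entanglement in the stabilizer formalism. arXiv:quant-ph/0406168, 2004.

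\bibitem{GW} P.~W. Glynn and W.~Whitt. Departures from many queues in series. \emph{Ann. Appl. Probab.}, 1:546--572, 1991.

\bibitem{GRSZ} P.~Groisman, A.~F. Ram\'irez, S.~Saglietti and S.~Zaninovich. GUE fluctuations near the axis in one-sided ballistic deposition. arXiv:2504.15837, 2025.

\bibitem{GRSZ2} P.~Groisman, A.~F. Ram\'irez, S.~Saglietti and S.~Zaninovich. A universality property for large deviations of RWRE close to the axis. arXiv:2601.19024, 2026.

\bibitem{HR} J.~M. Harrison and M.~I. Reiman. Reflected Brownian motion on an orthant. \emph{Ann. Probab.}, 9:302--308, 1981.

\bibitem{JHN} C.~Jonay, D.~A. Huse and A.~Nahum. Coarse-grained dynamics of operator and state entanglement. arXiv:1803.00089, 2018.

\bibitem{KPS} I.~Karatzas, S.~Pal and M.~Shkolnikov. Systems of Brownian particles with asymmetric collisions. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 52:323--354, 2016.

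\bibitem{KRPS} C.~W. von Keyserlingk, T.~Rakovszky, F.~Pollmann and S.~L. Sondhi. Operator hydrodynamics, OTOCs, and entanglement growth in systems without conservation laws. \emph{Phys. Rev. X}, 8:021013, 2018.

\bibitem{KMT} J.~Koml\'os, P.~Major and G.~Tusn\'ady. An approximation of partial sums of independent RV's, and the sample DF. II. \emph{Z. Wahrsch. Verw. Gebiete}, 34:33--58, 1976.

\bibitem{Mezei} M.~Mezei. Membrane theory of entanglement dynamics from holography. \emph{Phys. Rev. D}, 98:106025, 2018.

\bibitem{NRVH} A.~Nahum, J.~Ruhman, S.~Vijay and J.~Haah. Quantum entanglement growth under random unitary dynamics. \emph{Phys. Rev. X}, 7:031016, 2017.

\bibitem{NVH} A.~Nahum, S.~Vijay and J.~Haah. Operator spreading in random unitary circuits. \emph{Phys. Rev. X}, 8:021014, 2018.

\bibitem{SS} T.~Sasamoto and H.~Spohn. Point-interacting Brownian motions in the KPZ universality class. \emph{Electron. J. Probab.}, 20, no.~87, 2015.

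\bibitem{SGGH} G.~M. Sommers, S.~Gopalakrishnan, M.~J. Gullans and D.~A. Huse. Zero-temperature entanglement membranes in quantum circuits. \emph{Phys. Rev. B}, 110:064311, 2024.

\bibitem{TR} R.~Thakur and S.~Roy. Dynamics of local quantum information in random unitary circuits. arXiv:2608.27440, 2026.

\bibitem{TW94} C.~A. Tracy and H.~Widom. Level-spacing distributions and the Airy kernel. \emph{Comm. Math. Phys.}, 159:151--174, 1994.

\bibitem{TW09} C.~A. Tracy and H.~Widom. Asymptotics in ASEP with step initial condition. \emph{Comm. Math. Phys.}, 290:129--154, 2009.

\bibitem{ZN} T.~Zhou and A.~Nahum. Emergent statistical mechanics of entanglement in random unitary circuits. \emph{Phys. Rev. B}, 99:174205, 2019.

\end{thebibliography}
\end{document}
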